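# Packing Steiner trees and connectors at high connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kriesell conjectured that a $2k$-edge-connected set of terminals is spanned by $k$ edge-disjoint Steiner trees. The best known sufficient connectivity was $5k+4$. We prove that $(23/9+o(1))k$ suffices in every graph, which is less than $2.56k$ for large $k$. When the non-terminals form an independent set, we prove the conjecture asymptotically: $(2+o(1))k$ suffices. We also prove that $(3+o(1))k$ suffices in every graph for $k$ edge-disjoint connectors, which is the asymptotic form of a conjecture of West and Wu. The last two constants are optimal.

## 1. Introduction

Graphs are finite and may have parallel edges. Let $G=(V,E)$ be a graph and $S\subseteq V$ a set of at least two *terminals*. The set $S$ is *$\lambda$-edge-connected* if every cut separating two terminals has at least $\lambda$ edges. A *Steiner tree* is a tree containing $S$. A *connector* is a family of edge-disjoint paths between terminals whose pairs of ends form a connected graph on $S$. Every connector contains a Steiner tree.

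Bérczi, Hörsch, Imolay and Schwarcz [1] study orientations that have $k$ arc-disjoint paths from a root to each terminal. As they point out, this is a relaxation of packing $k$ Steiner trees. Connectivity $2k$ guarantees the orientation, by a theorem of Nash-Williams. The central open question is whether it also guarantees the trees.

**Kriesell's conjecture [2].** If $S$ is $2k$-edge-connected, there are $k$ edge-disjoint Steiner trees.

### Previous results

- The case $S=V$ follows from the Tutte–Nash-Williams theorem. Kriesell [2] proved the case where all non-terminals have even degree.
- For general graphs, Lau [3] proved that $24k$ suffices. West and Wu [4] lowered this to $6.5k$, and DeVos, McDonald and Pivotto [5] to $5k+4$.
- When $V\setminus S$ is independent, Frank, Király and Kriesell [6] proved that $3k$ suffices. The general bounds above all build on this case.
- For $k$ edge-disjoint connectors, West and Wu [4] showed that $10k$ suffices and $3k-1$ does not, and conjectured that $3k$ suffices. The best upper bound was $6k+6$ [5]. Čada, Kabela, Kaiser and Vrána [7] disproved the exact conjecture, leaving the leading constant undetermined.

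### New results

For every $\delta>0$ there is $k_0$ such that the following hold for all $k\ge k_0$. The threshold $k_0$ does not depend on $G$ or $S$.

**Theorem A.** If $S$ is $(23/9+\delta)k$-edge-connected, then $G$ has $k$ edge-disjoint Steiner trees.

**Theorem B.** If $S$ is $(2+\delta)k$-edge-connected and $V\setminus S$ is independent, then $G$ has $k$ edge-disjoint Steiner trees.

**Theorem C.** If $S$ is $(3+\delta)k$-edge-connected, then $G$ has $k$ edge-disjoint connectors.

The constant $2$ in Theorem B is optimal: a long cycle with all edge multiplicities $k-1$ has too few edges for $k$ spanning trees. The constant $3$ in Theorem C is optimal by the examples in [4]. Theorem A also shows that, for large values, the optimum of the orientation problem in [1] is at most $23/9+o(1)$ times the maximum number of edge-disjoint Steiner trees.

We do not prove Kriesell's conjecture itself. For general graphs the optimal constant now lies between $2$ and $23/9$, and we make no improvement for small $k$.

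### Method

We represent small subtrees of $G$ by subspaces of a vector space. A family of subspaces has a *strength*, which generalizes partition-connectivity and is a form of slope semistability. Sections 2 and 3 show that subspaces can be merged into colour classes, and fractional choices can be rounded, with only an additive loss of strength. Sections 4–6 prove Theorems A and C, and Section 7 proves Theorem B.

The rounding combines the Beck–Fiala argument [8] with the iterative refinement of Linhares, Olver, Swamy and Zenklusen [9]. The merging lemma is a spanning analogue of colouring bounds for intersections of matroids [10, 11]. The use of splitting-off and tight cuts follows [2, 3, 5].

Besides the minimax theorem, we use three classical results.

- **Mader's theorem** ([12], as stated in [5]). Suppose a vertex $v$ has positive degree other than $3$ and is incident with no cut edge. Then two edges $vu,vw$ can be replaced by an edge $uw$ without changing the edge-connectivity between any two vertices other than $v$.
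- **Matroid union** [13]. For matroids on $E$ with rank functions $r_1,\dots,r_k$, the largest union of one independent set from each has size $\min_{A\subseteq E}\big(|E\setminus A|+\sum_i r_i(A)\big)$.
- **Edmonds' matching polytope theorem for a cycle** [13]. A nonnegative vector on the edges of a cycle of length $n\ge2$ is a convex combination of matchings if consecutive entries sum to at most $1$ and the total is at most $\lfloor n/2\rfloor$.

## 2. Strong systems of subspaces

All vector spaces are finite-dimensional over $\mathbb F_2$. For subspaces $U,Z$ of a space $W$, put $\dim_ZU=\dim(U+Z)-\dim Z$.

A *system* in $W$ is a finite indexed family of subspaces $U_e$ with real weights $w_e$. Weights are $1$ unless specified. Given a target $m$, the *surplus* of a subspace $Z$ is
$$\sigma(Z)=\sum_e w_e\dim_ZU_e-m\dim_ZW .$$
A system with nonnegative weights is *$m$-strong* if $\sigma(Z)\ge0$ for all $Z$. Strength scales with the weights. The union of an $m$-strong and an $m'$-strong system is $(m+m')$-strong.

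A *flag* is a chain $0=Z_0\subset\dots\subset Z_t=W$. Its *cells* are the spaces $Q_j=Z_j/Z_{j-1}$. The *trace* of $U$ in $Q_j$ is $U^j=((U\cap Z_j)+Z_{j-1})/Z_{j-1}$. We have
$$\sum_j\dim U^j=\dim U,\qquad (U+U')^j\supseteq U^j+U'^j. \tag{1}$$
The traces of a system form a system in $Q_j$. We write $\sigma_j$ for its surplus function, with the same target $m$.

To *split* $Q_j$ at a proper nonzero subspace $Y$ is to refine the flag so that $Q_j$ is replaced by $Y$ and $Q_j/Y$. The new traces are $U^j\cap Y$ and $(U^j+Y)/Y$. A subspace $Y'$ of the cell $Y$ has surplus $\sigma_j(Y')-\sigma_j(Y)$. A subspace $Y'/Y$ of the cell $Q_j/Y$ has surplus $\sigma_j(Y')$. This gives the following rule, for arbitrary real weights.

> **Splitting rule.** If $\sigma_j\ge-b$ everywhere and $\sigma_j(Y)\le0$, then after splitting at $Y$ both new cells have surplus at least $-b$ everywhere.

**Lemma 2.1.** Let $b\ge0$ and let the weights be nonnegative. If $\sigma_j\ge-b$ in every cell of a flag, then the system is $(m-b)$-strong.

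*Proof.* By (1), $\dim_ZU\ge\sum_j\dim_{Z^j}U^j$, with equality for $U=W$. Hence $\sigma(Z)\ge\sum_j\sigma_j(Z^j)$. The terms with $Z^j=Q_j$ vanish, and there are at most $\dim_ZW$ other terms. ∎

For a finite nonempty set $h$, let $W(h)$ be the space of even subsets of $h$ under symmetric difference. A hypergraph on $A$ is connected exactly when the spaces $W(h)$ of its hyperedges span $W(A)$. For a partition $\mathcal P$ of $A$, let $\rho_{\mathcal P}(h)$ be the number of classes meeting $h$, minus one.

**Lemma 2.2.** Give the hyperedges of a hypergraph on $A$ weights $w_h\ge0$. If $\sum_hw_h\rho_{\mathcal P}(h)\ge m(|\mathcal P|-1)$ for every partition $\mathcal P$, then the spaces $W(h)$ form an $m$-strong system in $W(A)$.

*Proof.* Let $Z$ have codimension $d$. Fix $a_0\in A$, and let $\pi(a)$ be the image of $\{a\}\triangle\{a_0\}$ in $W(A)/Z$. Choose a basis $\pi(a_1),\dots,\pi(a_d)$, and let $L_j$ be the span of its first $j$ vectors. Put $a$ in class $j$ if $j$ is least with $\pi(a)\in L_j$. This is a partition $\mathcal P$ into $d+1$ nonempty classes.

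If $b_0,\dots,b_t\in h$ lie in classes $j_0<\dots<j_t$, then the vectors $\pi(b_i)+\pi(b_0)$ for $1\le i\le t$ are independent. Thus $\dim_ZW(h)\ge\rho_{\mathcal P}(h)$, and $\sigma(Z)\ge0$. ∎

The next lemma merges many subspaces into $k$ subspaces. Its loss does not depend on the number of merges.

**Lemma 2.3.** Let $m\ge0$ and $rm<k$. Suppose that $F_1,\dots,F_k,L_1,\dots,L_n$ is $m$-strong and each $L_t$ has dimension at most $r$. Then each $L_t$ can be added to one of the $F_i$ so that the resulting $k$ subspaces form an $(m-r)$-strong system.

*Proof.* We merge the $L_t$ one at a time. We maintain a flag, initially trivial, in which every cell has surplus at least $-r$ for the current system and the target $m$.

Let $L$ be the next subspace. First apply the splitting rule until every proper nonzero subspace of every cell has positive surplus. Call a cell *critical* if $\sigma_j(0)\le0$. In a critical cell with $L^j\ne0$ we have $\sigma_j(L^j)\ge0$, so
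$$0\ge\sigma_j(0)-\sigma_j(L^j)=\sum_U\dim(U^j\cap L^j)-m\dim L^j,$$
where $U$ ranges over the current system. Hence at most $m\dim L^j$ indices $i$ satisfy $F_i^j\cap L^j\ne0$. Over all critical cells this excludes at most $m\dim L<k$ indices. Choose an index $i$ that is not excluded, and replace the two members $F_i,L$ by $F_i+L$.

Every surplus drops by at most $r$, so positive surpluses remain above $-r$. In a critical cell, $\sigma_j(0)$ does not drop, by (1) and the choice of $i$. The surplus of a whole cell is always zero. The invariant is therefore preserved, and Lemma 2.1 finishes the proof. ∎

**Lemma 2.4.** Suppose that $F_1,\dots,F_k,L_1,\dots,L_n$ is $k$-strong and each $L_t$ has dimension at most one. Then each $L_t$ can be added to one of the $F_i$ so that all $k$ resulting subspaces equal $W$.

*Proof.* Let $r_i$ be the rank function of the matroid on $[n]$ represented by the $L_t$ in $W/F_i$. For $A\subseteq[n]$, put $Z=\sum_{t\in A}L_t$. Strength gives
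$$n-|A|\ \ge\ \sum_i(\dim_ZW-\dim_ZF_i)=\sum_i\big(\dim(W/F_i)-r_i(A)\big).$$
By matroid union, there are disjoint subsets of $[n]$ that give bases of $W/F_1,\dots,W/F_k$. ∎

**Corollary 2.5.** Let $k\ge3$, and put
$$m_1=k/2+3,\qquad m_2=k/6+3,\qquad m_3=k/3 .$$
For $r=1,2,3$, let $\mathcal U_r$ be an $m_r$-strong unit-weight system of subspaces of dimension at most $r$. Then the members of the three systems can be coloured with $k$ colours so that every colour spans $W$.

*Proof.* Start with all $F_i=0$. Merge $\mathcal U_3$ using Lemma 2.3 with $m=k/3-1$. The result is $(k/3-4)$-strong, so together with $\mathcal U_2$ it is $(k/2-1)$-strong. Merging $\mathcal U_2$ gives $k$ subspaces that are $(k/2-3)$-strong. Now add $\mathcal U_1$ and apply Lemma 2.4. ∎

## 3. Rounding with additive loss

Consider finitely many systems, each with its own space and target $m$, and each initially $m$-strong. We change their weights, always keeping them in $[-1,1]$. We also keep a set $\Lambda$ of *live* indices.

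At any time we may raise weights or shrink $\Lambda$. We may also *move*: change the weights continuously along a direction supported on $\Lambda$. Moves are supervised by a referee.

**Lemma 3.1.** For every $D>0$ the referee has a strategy with the following properties.

1. Before each move, the referee imposes at most $D^{-1}\sum_{e\in\Lambda}\dim U_e$ homogeneous linear equations on its direction.
2. The referee may interrupt a move, but does so only finitely often.
3. Whenever all weights are nonnegative, each system is $(m-2D)$-strong.

*Proof.* The referee keeps a flag in each space, initially trivial. A cell $Q_j$ is *active* if $\sum_{e\in\Lambda}\dim U_e^j\ge D$. Whenever a proper nonzero subspace of an active cell has surplus zero, the referee splits the cell there, interrupting the current move if there is one. The number of splits is bounded by the total dimension of the spaces.

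Before a move, the referee requires $\sigma_j(0)$ to stay constant in every active cell. By (1), the number of these equations is as claimed.

By the splitting rule, active cells always have nonnegative surplus. An inactive cell has nonnegative surplus at the first moment it is inactive, and it is never split afterwards. From that moment on, only weights that were then live can decrease, each by at most $2$. Its surplus therefore stays at least $-2D$. Apply Lemma 2.1. ∎

**Lemma 3.2.** Let the weights $w_e\in[0,1]$ of finitely many systems be functions of finitely many independent random variables, each with finitely many values. Assume that:

- the variables are divided into $q$ classes, and each $w_e$ depends on at most one variable from each class;
- for each variable, the sum of $\dim U_e$ over the weights depending on it is at most $\Delta$.

If each system is $m$-strong with weights $\mathbb Ew_e$, then for some outcome each system is $(m-2q(\Delta+1))$-strong.

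*Proof.* We can fix the classes one at a time, taking expectations over the classes not yet fixed. So it suffices to treat $q=1$.

We vary the distributions of the variables. The expected weights are affine functions of these distributions. Call a variable *floating* if its support has at least two values, and let $\Lambda$ index the weights that depend on floating variables.

Suppose $N\ge1$ variables are floating. The changes of distributions within the current supports form a space of dimension at least $N$. The referee with $D=\Delta+1$ imposes fewer than $N$ equations. Follow a permitted nonzero direction until a probability becomes zero or the referee interrupts. After finitely many moves no variable is floating. ∎

## 4. The structure of minimal graphs

Let $S$ be $\lambda$-edge-connected, where $\lambda\ge2$ is an integer. A *tight cut* is a cut of exactly $\lambda$ edges that separates two terminals. Write $d(X)$ for the number of edges leaving a vertex set $X$.

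### Reduction

Delete edges that lie in no tight cut, one at a time, and delete isolated non-terminals. When this is no longer possible there is no cut edge, because a cut edge would have no terminal on one side and would lie in no tight cut. If some non-terminal now has degree other than $3$, apply Mader's theorem and repeat.

These operations preserve the connectivity hypothesis, and they keep $V\setminus S$ independent if it was. Packings of Steiner trees or connectors lift back to the original graph. So we may assume:

> Every non-terminal has degree $3$, and every edge lies in a tight cut.

A tight cut contains at most one edge at any non-terminal, since otherwise moving that vertex across would give a smaller cut. In particular, every non-terminal has three distinct neighbours.

### A laminar family

Fix a terminal $s_0$. Call $X\subseteq V\setminus\{s_0\}$ *tight* if it contains a terminal and $d(X)=\lambda$. We claim there is a laminar family of tight sets such that every edge leaves one of its members.

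Start with all tight sets, viewed as a multiset. Suppose two members $X,Y$ intersect and neither contains the other. If $X\cap Y$ contains a terminal, replace them by $X\cap Y$ and $X\cup Y$. Otherwise replace them by $X\setminus Y$ and $Y\setminus X$.

Each edge occurs in the two new cuts at most as often as in the two old cuts, and both new cuts have at least $\lambda$ edges. So the new sets are tight and their cuts cover the same edges. The sum of $|X||V\setminus X|$ over the multiset decreases, so the process ends in a laminar family.

Add $V$ and all terminal singletons to obtain a laminar family $\mathcal L$. For a non-singleton $X\in\mathcal L$, let $A_X$ be its set of *children*, the maximal members properly contained in $X$. The *home* of a non-terminal is the smallest member containing it. Adjacent non-terminals have different homes.

Let $v$ be a non-terminal with home $X$. At most one of its edges leaves $X$. Its other edges enter children of $X$. These children are distinct, because each child is a tight set or a single terminal. Direct these edges away from $v$ and call them its *down edges*. Call $v$ *free* if it has three down edges, and *hanging* if it has two.

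Every edge that is still undirected joins two children of some $X\in\mathcal L$. Subdivide it by a new non-terminal, called a *link*, with home $X$ and two down edges.

All edges are now directed. Regarding each occurrence of a terminal as a separate leaf, the graph becomes a disjoint union of rooted trees. The roots are the links and free vertices, and the other inner vertices are hanging.

If a down edge enters a child $Y$, then all vertices below that edge lie in $Y$, and their homes are contained in $Y$. Hence distinct non-terminals of one tree have distinct homes.

For a non-terminal $v$ with home $X$, let $h_v\subseteq A_X$ be the set of children entered by its down edges. For a free vertex $v$, let $\phi_{\mathcal P}(v)$ be $0$, $2$ or $3$ according as $h_v$ meets one, two or three classes of $\mathcal P$.

**Lemma 4.1.** For every partition $\mathcal P$ of $A_X$, with sums over the vertices whose home is $X$,
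$$\sum_{v\text{ link}}2\rho_{\mathcal P}(h_v)+\sum_{v\text{ hanging}}\rho_{\mathcal P}(h_v)+\sum_{v\text{ free}}\phi_{\mathcal P}(v)\ \ge\ \lambda(|\mathcal P|-1). \tag{2}$$

*Proof.* Assume $|\mathcal P|\ge2$, and work in the graph before subdivision. For each class, take the union of its children, and add the non-terminals with home $X$ that have at least two down edges into this union. Each resulting set separates terminals, so their cut sizes sum to at least $\lambda|\mathcal P|$.

We compute this sum. An edge corresponding to a link contributes $2\rho_{\mathcal P}(h_v)$. The edges of a free vertex contribute $\phi_{\mathcal P}(v)$. The three edges of a hanging vertex contribute $1+\rho_{\mathcal P}(h_v)$, and exactly one of them leaves $X$. Every other edge leaving $X$ contributes $1$. The sum is therefore the left side of (2) plus $d(X)$. Finally, $d(X)\le\lambda$. ∎

### Blocks

A *block* is a subtree of one of the rooted trees that has at least one edge and whose leaves are all terminals. Its highest vertex is its *top*. For a non-terminal $v$ of a block $B$, let $h_v(B)\subseteq h_v$ correspond to the down edges of $v$ that belong to $B$. Define
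$$W=\bigoplus_XW(A_X),\qquad U(B)=\bigoplus_{v}W(h_v(B))\subseteq W,$$
where the summand for $v$ lies in the summand for its home. A block with $r+1$ leaves has $\dim U(B)=r$.

**Lemma 4.2.** If the spaces $U(B)$ of a set of blocks span $W$, then the leaf sets of these blocks form a connected hypergraph on $S$.

*Proof.* For each $X$, the sets $h_v(B)$ with $v$ at home in $X$ form a connected hypergraph on $A_X$. The block $B$ has a leaf in every member of $h_v(B)$. By induction up $\mathcal L$, all terminals of $X$ lie in one component. Take $X=V$. ∎

## 5. Three fractional packings of blocks

The *core* of a block is its part within distance three of its top. Put
$$c_1=3,\qquad c_2=7/3,\qquad c_3=2 .$$

**Lemma 5.1.** For each $r\in\{1,2,3\}$, the blocks with at most $r+1$ leaves have a nonnegative weighting with the following properties.

(a) The blocks containing any given non-terminal have total weight at most $c_r$.

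(b) The spaces $U(B)$ form a $\lambda$-strong system in $W$.

(c) The total weight of each core is distributed among blocks by the following random rule. From each non-terminal three levels below the top, continue along a downward path to a terminal, choosing each step uniformly and independently.

*Proof.* **Construction.** Choose an *axis* in each rooted tree. If the root is a link, the axis is the edge it subdivides. If the root is free, the axis is one of its three edges, to be chosen at random below. Each non-terminal other than a link then has two *outward* edges, which lead away from the axis. At a hanging vertex these are its down edges.

We grow random branches of three types. Every branch stops on reaching a terminal. On reaching a non-terminal:

- type $\mathsf P$ continues as type $\mathsf P$ along a uniformly random outward edge;
- type $\mathsf F$ continues as type $\mathsf P$ along both outward edges;
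- type $\mathsf D$ continues as type $\mathsf F$ along a uniformly random outward edge.

A *seed* starts two branches of specified types, assigned to its two sides in random order. A seed on the axis sends one branch to each end of the axis. A seed at a vertex sends one along each outward edge. Each seed thus produces a random block.

Place seeds with the weights below, and divide the weight of each seed among blocks according to their probabilities. Vertex seeds are placed only at free and hanging vertices.

| $r$ | On the axis | At an end of the axis | At any other vertex |
|---|---|---|---|
| 1 | $2\,\mathsf{PP}$ | $1\,\mathsf{PP}$ | $1\,\mathsf{PP}$ |
| 2 | $\frac43\mathsf{FP}+\frac23\mathsf{DP}$ | $\frac13\mathsf{FP}$ | $\frac23\mathsf{FP}$ |
| 3 | $2\,\mathsf{FD}$ | none | $\frac12\mathsf{FF}$ |

A branch of type $\mathsf P$ has one leaf and the other types have at most two, so the blocks have at most $r+1$ leaves. Every branch arriving three levels below the top has type $\mathsf P$. This gives (c).

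**Loads.** Let $(p,f,d)$ be the total weights of branches of types $\mathsf P,\mathsf F,\mathsf D$ arriving at a vertex. They send $(p/2+f,\ d/2,\ 0)$ along each outward edge. Adding the branches from the seeds at that vertex, induction gives the following values.

| $r$ | $(p,f,d)$ at an end of the axis | $(p,f,d)$ at any other vertex |
|---|---|---|
| 1 | $(2,0,0)$ | $(2,0,0)$ |
| 2 | $(1,\frac23,\frac13)$ | $(\frac43,\frac13,0)$ |
| 3 | $(0,1,1)$ | $(1,\frac12,0)$ |

The blocks that use both outward edges of a vertex have total weight $f$ plus the seed weight there. This equals $1$ in every case. The blocks that use exactly one outward edge have weight $p+d=c_r-1$. A link has load $2$. This proves (a) for every choice of axes.

**Strength.** Fix $X$. Consider the weighted hypergraph on $A_X$ formed by the sets $h_v(B)$ with $v$ at home in $X$. A link contributes $h_v$ with weight $2$, and a hanging vertex contributes $h_v$ with weight $1$. These match their terms in (2) for every choice of axes.

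Let $v$ be free with $h_v=\{a,b,c\}$, and let its axis enter $a$. At an end of the axis we have $p+d=2-f$. So $v$ contributes

- $\{a,b,c\}$ with weight $f$;
- $\{b,c\}$ with weight $1-f$;
- $\{a,b\}$ and $\{a,c\}$, each with weight $1-f/2$.

The weighted sum of $\rho_{\mathcal P}$ over these four sets equals $\phi_{\mathcal P}(v)$, except possibly when $\mathcal P$ splits $h_v$ as $b\,|\,ac$ or $c\,|\,ab$.

We claim that the axes of the free vertices with home $X$ can be chosen at random so that the expected hypergraph satisfies the hypothesis of Lemma 2.2 with $m=\lambda$. Suppose not. By the minimax theorem, there are partitions $\mathcal P_1,\dots,\mathcal P_N$, with repetitions allowed, such that every choice of axes gives
$$\sum_{i=1}^N\sum_hw_h\rho_{\mathcal P_i}(h)<\lambda\sum_{i=1}^N(|\mathcal P_i|-1). \tag{3}$$

Take the multiset of all classes of these partitions. Repeatedly replace two intersecting, incomparable sets by their intersection and union. This terminates because the sum of squared sizes increases. It preserves the number of sets, and every element remains in exactly $N$ of them. For any $h$, the number of sets meeting $h$ does not increase.

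The final multiset is laminar. By repeatedly removing one copy of each maximal set, we divide it into $N$ partitions that form a chain under refinement. These partitions still satisfy (3) for every choice of axes.

In a chain, all partitions that split a triple into exactly two parts isolate the same element. For each free vertex choose the axis entering that element, or any axis if there is none. Every free vertex now contributes exactly $\phi_{\mathcal P_i}(v)$ to every partition in the chain. Then (3) contradicts (2), and the claim follows.

Choose the axes in this way for every $X$, and take expected block weights. Properties (a) and (c) are preserved. By Lemma 2.2, the system in each summand $W(A_X)$ is $\lambda$-strong. Lemma 2.1, applied to the flag of partial direct sums, gives (b). ∎

## 6. Proofs of Theorems A and C

We first turn the fractional packings into disjoint blocks.

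**Lemma 6.1.** For every $\varepsilon\in(0,1)$ there is a constant $C$ with the following property. Let $m_1,m_2,m_3\ge0$ satisfy
$$\sum_{r=1}^3c_r(m_r+C)\le(1-\varepsilon)^2\lambda .$$
Then there are sets of blocks $\mathcal B_1,\mathcal B_2,\mathcal B_3$ such that:

- all the blocks are pairwise edge-disjoint;
- each block in $\mathcal B_r$ has at most $r+1$ leaves;
- the spaces $U(B)$ for $B\in\mathcal B_r$ form an $m_r$-strong system.

*Proof.* Multiply the $r$th weighting of Lemma 5.1 by $(m_r+C)/((1-\varepsilon)\lambda)$. The combined load at every non-terminal is at most $1-\varepsilon$.

Regard cores from different weightings as different, and let $y_K$ be the weight of a core $K$. By (c), the space $U(B)$ depends only on the core of $B$. For a non-terminal $v$, let $a_v$ be the total weight of blocks that contain $v$ and have their top strictly above $v$.

**A random packing.** Independently, each non-terminal $v$ makes two independent choices. It picks a uniformly random down edge, its *exit*. It also *proposes* at most one core with top $v$, proposing $K$ with probability $y_K/(1-a_v)$. By the load bound, it proposes nothing with probability at least $\varepsilon$.

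Process each tree from the root downwards. *Accept* the proposal at $v$ if $v$ lies in no previously accepted block. Extend an accepted core to a block by following exits. If two blocks of a tree meet, one contains the top of the other. So the accepted blocks share no non-terminal and are edge-disjoint.

Each core $K$ is accepted with probability $y_K$. We prove this by induction on the depth of its top $v$. Acceptance of a core with a higher top is independent of the exits below that top. By induction and (c), each block with a higher top therefore occurs with probability equal to its weight. At most one accepted block contains $v$, so $v$ is covered from above with probability $a_v$. This event is independent of the proposal at $v$, which gives the claim.

**Making it local.** Call $v$ *sheltered* if it is a root, or if both of the following hold:

- the exit of its parent does not lead to $v$;
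- none of its proper ancestors within distance three proposes a core.

A sheltered vertex is never covered from above. Each vertex is sheltered with probability at least $\varepsilon^3/2$. These events are independent for vertices spaced three apart on an upward path.

Choose $N$ with $(1-\varepsilon^3/2)^N\le\varepsilon^2$. *Keep* an accepted core with top $v$ if $v$ or one of its $3N$ nearest ancestors is sheltered. This extra condition fails with probability at most $\varepsilon^2$, independently of the proposal at $v$. Since $1-a_v\ge\varepsilon$,
$$\Pr(K\text{ is kept})\ge y_K-\varepsilon^2\,\frac{y_K}{1-a_v}\ge(1-\varepsilon)y_K .$$
Give each core the indicator of being kept as its weight. In expectation, the $r$th system is then $(m_r+C)$-strong.

At and below a sheltered vertex, the process is unaffected by all higher choices. Hence whether $K$ is kept depends only on the choices at its top and at the $3N+3$ nearest ancestors of its top.

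Treat the two choices at a vertex as one variable, and classify variables by depth modulo $3N+4$. Each indicator depends on at most one variable from each class. Non-terminals have degree at most three, so each variable affects a number of cores bounded in terms of $N$. Lemma 3.2 now gives an outcome whose loss of strength is bounded in terms of $\varepsilon$ alone. Let $C$ be this bound. ∎

**Proof of Theorem A.** Let $\lambda=\lceil(23/9+\delta)k\rceil$, and choose $\varepsilon$ with $(1-\varepsilon)^2(23/9+\delta)>23/9$. For the values $m_r$ of Corollary 2.5,
$$\sum_rc_rm_r=3\cdot\frac k2+\frac73\cdot\frac k6+2\cdot\frac k3+16=\frac{23}9k+16 .$$
So Lemma 6.1 applies when $k$ is large. By Corollary 2.5, the blocks can be coloured with $k$ colours so that every colour spans $W$. By Lemma 4.2, every colour contains a Steiner tree. ∎

**Proof of Theorem C.** Let $\lambda=\lceil(3+\delta)k\rceil$, and choose $\varepsilon$ with $(1-\varepsilon)^2(3+\delta)>3$. For large $k$, Lemma 6.1 applies with $m_1=k$ and $m_2=m_3=0$. The blocks of $\mathcal B_1$ are paths between terminals. Lemma 2.4, with all $F_i=0$, divides them into $k$ classes that each span $W$. By Lemma 4.2, each class is a connector. ∎

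## 7. Proof of Theorem B

Apply the reduction at the start of Section 4. Every non-terminal now has three distinct terminal neighbours. Replace each non-terminal by the triple of its neighbours, and keep the edges between terminals as pairs. This gives a hypergraph $H$ on $S$.

Every bipartition of $S$ is crossed by at least $\lambda$ hyperedges, as one sees by placing each non-terminal with the majority of its neighbours. It suffices to find $(1/2-o(1))\lambda$ disjoint connected spanning subhypergraphs of $H$.

We work in $W(S)$, identifying a nonzero vector with its span. The *shadow* of a hyperedge $h$ of weight $x$ is defined as follows.

- If $h$ is a pair, it is the nonzero vector of $W(h)$, with weight $x$.
- If $h$ is a triple, it consists of the three nonzero vectors of $W(h)$, each with weight $x/2$.

In this section, a weighted hypergraph is *$m$-strong* if its shadows form an $m$-strong system.

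A unit-weight hyperedge meeting $t\ge2$ classes of a partition has shadow weight $t/2$ across that partition. So a partition with $p\ge2$ classes is crossed by shadow weight at least $\lambda p/2$. By Lemma 2.2, $H$ is $\lambda/2$-strong.

The next lemma removes many connected subhypergraphs at once. Its additive loss does not depend on how many are removed.

**Lemma 7.1.** For every $\eta\in(0,1)$ there is a constant $C$ with the following property. Let $H$ be a hypergraph of pairs and triples on $S$, with its hyperedges partitioned into $H_1,\dots,H_g$, and let $0<\xi\le1/2$. Suppose that

- each $H_i$ is $1$-strong with all weights $\xi$;
- $H$ is $m$-strong with all weights $1-(1+\eta)\xi$.

Then there are connected spanning subhypergraphs $T_i\subseteq H_i$ such that $H\setminus\bigcup_iT_i$ is $(m-C)$-strong.

*Proof.* We describe a process that *buys* hyperedges. At the end, $T_i$ will consist of the bought hyperedges of $H_i$. Put $L=\lceil2/\eta\rceil$.

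**The state.** The state has three parts.

- Some hyperedges are *open* and have values $x_h\in(0,1)$. Initially all are open, with $x_h=\xi$.
- There is a list of nonzero vector spaces, called *tasks*. Each shadow vector of an open hyperedge, weighted according to $x_h$, is either represented by a nonzero vector in one task or has been dropped. Initially there are $g$ copies of $W(S)$, and the $i$th holds the shadows of $H_i$.
- There are pending *lotteries*, initially none. A lottery is a probability distribution on subsets of a ground set of at most $2L$ hyperedges.

We maintain two invariants.

**(I1)** The vectors in every task form a $1$-strong system.

**(I2)** Take the bought hyperedges, any possible outcome of each lottery, and any set of open hyperedges whose vectors span all tasks. Their union contains a connected spanning subhypergraph of every $H_i$.

**Basic operations.** The following operations preserve both invariants.

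- If a proper nonzero subspace $Y$ of a task $Q$ has surplus zero, split $Q$ into $Y$ and $Q/Y$. Vectors in $Y$ go to $Y$, and the others go to their images in $Q/Y$.
- When an open hyperedge is bought, close it and replace each task by its quotient by that hyperedge's vectors in it. Drop zero vectors and delete zero-dimensional tasks. Buying a closed hyperedge does not affect the tasks.
- If $x_h$ reaches $1$, buy $h$. If it reaches $0$, close $h$ and remove its vectors.
- If a lottery has only one possible outcome, buy that outcome and remove the lottery.

Combine equal vectors of the same hyperedge within a task, adding their weights. Every open hyperedge then has one of three forms:

1. at most one vector, of weight at most $x_h$;
2. the three nonzero vectors of a two-dimensional subspace of one task, each of weight $x_h/2$;
3. two vectors in different tasks, of weights $x_h$ and $x_h/2$.

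This list is closed under splitting and taking quotients.

**Threads.** Call a task *tight* if its total weight equals its dimension. Since $x_h<1$, the three forms show that a tight task $Q$ holds vectors of $d(Q)\ge2$ hyperedges.

Let $t(h)\le2$ be the number of tight tasks that hold a vector of the open hyperedge $h$. Call $h$ *regular* if $t(h)=2$. Let $f$ be the number of open hyperedges minus the number of tight tasks. Double counting gives
$$2f=\sum_{Q\text{ tight}}(d(Q)-2)+\sum_{h\text{ open}}(2-t(h)). \tag{4}$$
In particular $f\ge0$, and at most $2f$ open hyperedges are irregular.

A *joint* is a tight task that holds vectors of exactly two hyperedges $h,h'$, both regular. Its total weight is less than two, so it has dimension one, and
$$x_h+x_{h'}\ge1. \tag{5}$$
Joints link the open hyperedges into paths and cycles, which we call *threads*. An irregular hyperedge is a path by itself.

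There are at most $5f$ paths. Indeed, a tight task that is not a joint either has $d(Q)\le3(d(Q)-2)$, or has $d(Q)=2$ and holds an irregular hyperedge. By (4), regular hyperedges have at most $6f$ incidences with such tasks. Each path of regular hyperedges uses two of these incidences, and there are at most $2f$ other paths.

**Creating lotteries.** Hyperedges are initially unmarked. We use two further operations.

*Marking.* If a thread has $2L$ consecutive unmarked hyperedges, mark them and call them a *group*. By (5), at least $L$ of them have value at least $1/2$. Choose $L$ such hyperedges and create a lottery that selects one of them uniformly. The members of the group remain open.

*Closing a cycle.* Suppose a thread is a cycle of $n<2L$ hyperedges, all unmarked. Its $n$ joints hold no other vectors, and its hyperedges have no vectors elsewhere. Summing the weights in the joints gives $\frac32\sum_hx_h=n$, so
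$$\sum_h(1-x_h)=n/3\le\lfloor n/2\rfloor .$$
View the hyperedges as the edges of a cycle whose vertices are the joints. By (5) and the matching polytope theorem, $1-x$ is a convex combination of matchings of this cycle. The complement of a matching contains an edge at every joint, and hence spans every joint.

Create the corresponding lottery on these complements. It contains each $h$ with probability $x_h$. Close the $n$ hyperedges and delete the $n$ joints.

Both operations preserve (I1) and (I2). Each hyperedge belongs to the ground set of at most one lottery.

**Costs.** Let $p_h$ be the probability that a pending lottery selects $h$, or zero if there is none. Define
$$\operatorname{cost}(h)=\begin{cases}1&\text{if $h$ is bought},\\ (1+\eta)x_h&\text{if $h$ is open and unmarked},\\ x_h+p_h&\text{if $h$ is open and marked},\\ p_h&\text{otherwise.}\end{cases}$$
Costs lie in $[0,2]$, and no operation increases a cost. For marking, this holds because $\eta x_h\ge1/L$ when $x_h\ge1/2$.

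We let the referee of Lemma 3.1 supervise the original shadows of $H$ in $W(S)$, with hyperedge weights $1-\operatorname{cost}(h)$. This system is initially $m$-strong, and the operations only raise its weights. The shadow of $h$ is live if $h$ is open or belongs to the ground set of a pending lottery. The live set only shrinks.

**Counting live vectors.** Apply the operations until none applies, giving priority to the basic ones. Let $\ell$ be the number of pending lotteries. We claim that the number of live vectors is at most $D_0(f+\ell)$, where $D_0$ depends only on $L$.

Consider a group whose lottery has been resolved and which still has an open member. The selected member is closed, so the group has consecutive members $h,h'$ with $h$ open and $h'$ closed. When they were marked, they shared a one-dimensional task that held only their vectors. Such a task is never split and never gains vectors. If it still existed, its weight would be at most $x_h<1$, contrary to (I1). So $h$ has lost one of its two vectors and is irregular.

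Thus every group with an open member has a pending lottery or an irregular member. The number $M$ of marked open hyperedges is therefore at most $2L(\ell+2f)$.

No entirely unmarked cycle remains, since it could be marked or closed. Removing the marked hyperedges from the threads leaves at most $5f+M$ paths, each with fewer than $2L$ hyperedges. The pending lotteries involve at most $2L\ell$ hyperedges. Each hyperedge has at most three shadow vectors, so the claim follows.

**Moving.** Take $D=D_0+1$ for the referee, and suppose $f+\ell>0$. Consider changes of the values $x_h$ that preserve the total weight in every tight task, together with changes of the lottery distributions within their supports. They form a space of dimension at least $f+\ell$. Costs are affine along these directions, and the referee imposes fewer than $f+\ell$ equations. So there is a permitted nonzero direction.

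Follow it until one of the following happens:

- a value $x_h$ reaches $0$ or $1$;
- a positive lottery probability reaches $0$;
- a positive surplus in a task reaches $0$;
- the referee interrupts.

Both invariants are preserved. Apply the operations again and repeat.

The process terminates. There are only finitely many closings, markings, splits, lost lottery outcomes and interruptions. Between these events, each move makes a further task tight, and tight tasks stay tight.

At termination $f+\ell=0$, so no hyperedge is open and no lottery is pending. By (I1) no task remains. By (I2) the bought hyperedges of each $H_i$ form a connected spanning subhypergraph $T_i$. The weight $1-\operatorname{cost}(h)$ is now the indicator that $h$ was not bought. Lemma 3.1 gives the result with $C=2D$. ∎

**Proof of Theorem B.** Fix $\eta\in(0,1)$, take $C$ from Lemma 7.1, and put $g=\lceil C/\eta\rceil$. Suppose the current hypergraph is $\mu$-strong.

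Assign each hyperedge independently and uniformly to one of $g$ parts. Lemma 3.2, with $q=1$ and $\Delta=3g$, gives a partition in which every part is $(\mu/g-6g-2)$-strong. There is $\mu_0=\mu_0(\eta)$ such that for $\mu\ge\mu_0$,
$$\frac\mu g-6g-2\ \ge\ \frac{\mu}{(1+\eta)g}\ \ge\ 2 .$$
For such $\mu$, apply Lemma 7.1 with $\xi=(1+\eta)g/\mu$ and $m=\mu-(1+\eta)^2g$. It removes $g$ disjoint connected spanning subhypergraphs and leaves strength at least
$$\mu-(1+\eta)^2g-C\ \ge\ \mu-(1+4\eta)g .$$

Start with $\mu=\lambda/2$ and repeat while $\mu\ge\mu_0$. This produces at least
$$\frac{\lambda/2-\mu_0}{1+4\eta}$$
disjoint connected spanning subhypergraphs. Choose $\eta$ with $8\eta<\delta$. If $\lambda\ge(2+\delta)k$ and $k$ is large, this number is at least $k$. ∎
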